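\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\Q{\mathbb{Q}}
\newcommand\cL{\mathcal{L}}
\newcommand\cT{\mathcal{T}}
\newcommand\cP{\mathcal{P}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fe{\mathfrak{e}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Hom{\operatorname{Hom}}

\begin{document}

\title{Handle pushing on surfaces and\\ the density of the Johnson image}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if the genus $g$ tends to infinity and $k/4g^2$ tends to $x<1$, then the image of the $k$-th Johnson homomorphism fills the proportion $x/(e^x-1)$ of its target. For a closed surface of fixed genus $g\ge3$ we prove that this proportion decays exponentially in $k$, and we find the rate of decay up to logarithmic factors in $g$.
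\end{abstract}

\section{Introduction}

The mapping class group of a surface acts on the nilpotent quotients of the fundamental group, and the Johnson homomorphisms \cite{J} \cite{Mo} linearize this action one degree at a time. For a surface of genus $g$ with one boundary component, the $k$-th Johnson homomorphism takes values in the space $\fh_{g,1}(k)$ of symplectic derivations of degree $k$ of a free Lie algebra. Let $\fm_{g,1}(k)$ be the rational span of its image, and let $\fm_g(k)\subset\fh_g(k)$ be the corresponding spaces for the closed surface. The dimension of the image is the rank of the $k$-th graded quotient of the Johnson filtration.

Morita \cite{Mo} discovered that the image is smaller than the target, and Hain \cite{H} proved that it is generated in degree one. Kawazumi and Kuno \cite{KK} traced Morita's obstruction to the self intersections of curves, and conjectured that the Turaev cobracket cuts out the image. The framed cobracket gives the Enomoto--Satoh trace \cite{ES} \cite{AKKN}, but even this finer constraint is insufficient in degree six \cite{MSS} \cite{KS}. Following work of Garoufalidis--Getzler \cite{GG}, Kupers--Randal-Williams \cite{KRW} and Felder--Naef--Willwacher \cite{FNW}, Naef and Willwacher \cite{NW} recently gave a formula for the cokernel in the stable range $k\le g/3$.

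This paper concerns the size of the image outside that range, as measured by the densities
$$\Delta_{g,1}(k):=\frac{\dim\fm_{g,1}(k)}{\dim\fh_{g,1}(k)},\qquad
\Delta_{g}(k):=\frac{\dim\fm_{g}(k)}{\dim\fh_{g}(k)}.$$
Our main result (Theorem \ref{main}) is that if $g\to\infty$ and $k/4g^2\to x$ with $0\le x<1$, then
$$\Delta_{g,1}(k)\longrightarrow\frac{x}{e^x-1}\qquad\text{and}\qquad
\Delta_{g}(k)\longrightarrow\frac{x}{e^x-1}.$$
This gives an asymptotic formula for the ranks of the Johnson quotients in all degrees $k\le(4-\varepsilon)g^2$. The cokernel is negligible throughout the stable range, and it takes up a positive proportion of the target once $k$ has the order of $g^2$.

The proof uses the mapping classes that push a handle along a loop. In \S\ref{sec:push} we expand their Johnson images in powers of the boundary of the handle. The $d$-th term contains $d-1$ intersection numbers of the loop with itself, so it may be viewed as a higher analogue of the self intersection operation of \cite{KK}. Counting the highest terms of these expansions gives both a lower and an upper bound for the Johnson image. In \S\ref{sec:pol} we estimate the dimension of the polarizations of a space of tensors, and in \S\ref{sec:law} we use these estimates to show that the two bounds agree.

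In \S\ref{sec:fixed} we fix $g\ge3$ and let $k\to\infty$. For the bordered surface the exponential growth rate of the image is $\rho_g:=g+\sqrt{g^2-1}$; this follows from the known relation (\ref{birman}) below. The closed surface is not covered by that argument. Its target $\fh_g$ has growth rate $\rho_g$, and we prove that $\lambda_g:=\limsup_k(\dim\fm_g(k))^{1/k}$ satisfies
$$\frac{c}{g\log g}\le\rho_g-\lambda_g\le\frac{C\log g}{g}$$
with absolute constants $c,C>0$ (Theorems \ref{gap} and \ref{growth}). In particular $\Delta_g(k)$ tends to zero exponentially. We do not prove the limit law for $x\ge1$, and we do not remove the logarithms. See Conjecture \ref{conj}.

\tableofcontents

\section{The Johnson image and handle pushing}
\label{sec:push}

We work over $\Q$. For a vector space $E$ we write $T(E)$ for the tensor algebra and $\cL(E)\subset T(E)$ for the free Lie algebra. A subscript indicates the length of words, and the members of a chosen basis are called letters. Facts about leading words and dimensions are collected in the Appendix.

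\subsection{Trees and derivations}

Let $|w|$ be the class of $w$ in the space of cyclic words $T(E)/[T(E),T(E)]$. A {\it tree} is a linear combination of classes $|uv|$ with $u,v\in\cL(E)$. Let $\cT(E)=\bigoplus_{\ell\ge2}\cT_\ell(E)$ be the space of trees. The elements of $\cT_{k+2}(E)$ are said to have degree $k$. Note that $|u[v,w]|=|[u,v]w|$. For a letter $Y$ put
$$\partial_Y|X_1\cdots X_\ell|:=\sum_{i:\,X_i=Y}X_{i+1}\cdots X_\ell X_1\cdots X_{i-1}.$$
It is standard that $\xi\mapsto\sum_YY\otimes\partial_Y\xi$ identifies $\cT_\ell(E)$ with the kernel of the bracket $E\otimes\cL_{\ell-1}(E)\to\cL_\ell(E)$. If $\xi$ has degree $e$ in $Y$, then
\begin{equation}\label{euler}
|Y\partial_Y\xi|=e\,\xi.
\end{equation}

Suppose $E$ has an alternating form $(\ \cdot\ )$, possibly degenerate. A tree $\xi$ defines a derivation of $\cL(E)$ and of $T(E)$ by
$$D_\xi(X):=\sum_Y(Y\cdot X)\,\partial_Y\xi,\qquad X\in E.$$
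The formula $\{\xi,\xi'\}:=D_\xi\xi'$ is a Lie bracket on $\cT(E)$, and $\xi\mapsto D_\xi$ is a Lie homomorphism \cite{Ko}. Let $\fm(E)$ be the Lie subalgebra generated by $\cT_3(E)\cong\Lambda^3E$.

\subsection{The Johnson images}

Let $g\ge3$ and $N:=2g$. Let $H$ be the first rational homology group of the surface, with a symplectic basis $\{A_i,B_i\}$. Put $\omega:=\sum_i[A_i,B_i]$ and $\fp:=\cL(H)/(\omega)$. The Lie algebra $\fp$ has trivial center. The targets of the Johnson homomorphisms are
$$\fh_{g,1}(k)=\cT_{k+2}(H),\qquad \fh_g(k)=\operatorname{Der}_k(\fp)/\fp_k,$$
where $\fp_k$ stands for the inner derivations of degree $k$.

We use the following known results. By Hain's theorem \cite{H}, the Lie algebras $\fm_{g,1}$ and $\fm_g$ are generated in degree one. Thus $\fm_{g,1}=\fm(H)$. Its image $\fm_{g,*}$ in $\operatorname{Der}(\fp)$ contains the inner derivations, and $\fm_g=\fm_{g,*}/\fp$. The map $\fm_{g,1}(k)\to\fm_{g,*}(k)$ is bijective for $k\ge3$ (\cite{MSS} Proposition 3.5), so
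\begin{equation}\label{birman}
\dim\fm_{g,1}(k)=\dim\fm_g(k)+\dim\fp_k,\qquad k\ge3.
\end{equation}

\subsection{Pushing a handle}

Let $E$ be a symplectic vector space and $z$ a new letter, which represents the boundary of an extra handle. For $X\in E$ let $\gamma_X$ be the derivation of $T(E\oplus\Q z)$ with
$$\gamma_X(Y)=(X\cdot Y)z\quad(Y\in E),\qquad\gamma_X(z)=[z,X].$$
Let $F_{k,d}(E)\subset\cT(E\oplus\Q z)$ be the space of trees with $d$ letters $z$ and $k+2-2d$ letters from $E$. It is a polynomial functor of $E$. For a Young diagram $\lambda$ we denote the Schur functor by $S_\lambda$, and we call the $S_\lambda(E)$-isotypic component of a $GL(E)$-module its {\it $\lambda$-part}.

The next proposition is a graded form of Birman's pushing construction \cite{Bir}.

\begin{prop}\label{push}
There is a unique linear map $P\colon\cL(E)\to\cT(E\oplus\Q z)$ with $P(X)=|zX|$ and $P([X,u])=\gamma_XP(u)$ for $X\in E$. On $\cL_k(E)$ it is a sum of maps $P_d\colon\cL_k(E)\to F_{k,d}(E)$, $d\ge1$, and the following hold.
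\begin{enumerate}
\item $P$ is injective.
\item Let $E'\supset E$ be symplectic, and let $p,q\in E'$ be orthogonal to $E$ with $(p\cdot q)=1$. Then $P(u)|_{z=[p,q]}\in\fm(E')$.
\item If $\xi\in\fm(E)$ has degree $k\ge2$, then $\gamma_X\xi\in P(\cL_{k+1}(E))$.
\item $P_d$ maps the $\lambda$-part of $\cL_k(E)$ into the sum of the $\mu$-parts of $F_{k,d}(E)$, where $\mu$ runs over the diagrams obtained from $\lambda$ by removing $2d-2$ boxes.
\end{enumerate}
\end{prop}

\begin{proof}
Take $E',p,q$ as in 2 and put $\xi_X:=|[p,q]X|\in\cT_3(E')$. The derivation $D_{\xi_X}$ sends $Y\in E$ to $(X\cdot Y)[p,q]$, $p$ to $[p,X]$, and $q$ to $[q,X]$. Hence the substitution $z=[p,q]$ intertwines $\gamma_X$ and $\{\xi_X,\ \}$.

This substitution is injective on trees. Indeed, it is injective on $T(E\oplus\Q z)$ and commutes with $\partial_Y$ for the letters $Y$ of $E$. By (\ref{euler}) it remains to consider trees in $z$ alone. These are the multiples of $|zz|$, and $\zeta:=|[p,q]^2|$ is not zero. We may therefore define $P$ by requiring $P(u)|_{z=[p,q]}$ to be the image of $u$ under the Lie homomorphism $X\mapsto\xi_X$. This proves existence and 2, and uniqueness is clear. Since $|[z,X]u|=|z[X,u]|$, we have $P_1(u)=|zu|$, which proves 1.

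We have $P([Y,Y'])=|z[Y,Y']|+(Y\cdot Y')|zz|$ and $\gamma_X|zz|=0$. So the span of $P(\cL(E))|_{z=[p,q]}$ and $\zeta$ is a Lie algebra, generated by the $\xi_X$ and the central element $\zeta$. For $\xi\in\cT_3(E)$ it contains $\{\xi,\xi_X\}=|[p,q]D_\xi X|$, and $\{\xi,\zeta\}=0$. It is therefore normalized by $\cT_3(E)$, and hence by $\fm(E)$. As $\zeta$ has degree two, 3 follows.

By the Dynkin--Specht--Wever theorem, $P|_{\cL_k(E)}$ is the restriction of
$$X_1\cdots X_k\longmapsto\tfrac1k\,\gamma_{X_1}\cdots\gamma_{X_{k-1}}|zX_k|.$$
Thus $P_d$ is a sum of maps that contract $d-1$ pairs of tensor factors and then apply a $GL(E)$-equivariant map. By Pieri's rule, the $\lambda$-part of $E^{\otimes k}$ lies in $W\otimes E^{\otimes2}$, where $W$ is the sum of the $\mu$-parts of $E^{\otimes(k-2)}$ with $\mu\subset\lambda$. Applying this to each contraction proves 4.
\end{proof}

We define the spaces of highest terms by
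$$\cP_{k,d}(E):=\{P_d(u)\ ;\ u\in\cL_k(E),\ P_e(u)=0\text{ for all }e>d\}.$$
Since $P$ is injective,
\begin{equation}\label{count}
\sum_{d\ge1}\dim\cP_{k,d}(E)=\dim\cL_k(E).
\end{equation}

\subsection{A degeneration of the Johnson image}
\label{subsec:deg}

Let $H=E\oplus V$ be an orthogonal decomposition into non-zero symplectic subspaces. Grade the trees by their {\it $V$-degree}, the number of letters from $V$. Let $\fe(k)$ be the span of the components of highest $V$-degree of the elements of $\fm_{g,1}(k)$, and put $\fe:=\bigoplus_k\fe(k)$. Then $\dim\fe(k)=\dim\fm_{g,1}(k)$. We write $D^0_\xi$ and $\{\ ,\ \}^0$ for the operations defined by the form which agrees with $(\ \cdot\ )$ on $E$ and has radical $V$.

\begin{lem}\label{deg}
\begin{enumerate}
\item $\fe$ contains $\cT_3(H)$ and is closed under $\{\ ,\ \}^0$.
\item $\fe(k)$ is stable under $\Hom(E,V)$, acting by derivations that kill $V$.
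\item $\cP_{k,d}(E)|_{z=[v,v']}\subset\fe(k)$ for all $v,v'\in V$.
\end{enumerate}
\end{lem}

\begin{proof}
The difference $\{\ ,\ \}-\{\ ,\ \}^0$ lowers the total $V$-degree by two, which gives 1. For $X\in E$ and $v\in V$, the derivation $D_{|Xv|}$ preserves $\fm_{g,1}$. It is the sum of $Y\mapsto(X\cdot Y)v$ on $E$, which raises the $V$-degree, and a derivation which lowers it. This gives 2. Assertion 3 for $(v\cdot v')=1$ follows from Proposition \ref{push}. It extends to $(v\cdot v')\ne0$ by homogeneity, and to all $v,v'$ because it is a Zariski closed condition.
\end{proof}

\section{Polarization of a space of tensors}
\label{sec:pol}

We need to know how much a space of tensors grows when some of its letters are replaced by new ones. The symplectic form plays no role in this section. We fix a number $0<x_0<1$.

\subsection{Short Young diagrams}

\begin{lem}\label{short}
There are $\delta,c>0$ depending only on $x_0$ with the following property. For large $N$ and $\ell\le x_0N^2+3$, the $\lambda$-parts of $H^{\otimes\ell}$ for which $\lambda$ has more than $(1-\delta)N$ rows have total dimension at most $e^{-cN}N^\ell$.
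\end{lem}

\begin{proof}
Put $r:=\lceil(1-\delta)N\rceil$. By the Robinson--Schensted--Knuth correspondence (\cite{St} Chapter 7), this dimension is at most the number of words of length $\ell$ with a strictly decreasing subsequence of length $r$. Search greedily for a prescribed sequence of $r$ letters in a random word. Each letter read is the one sought with probability $1/N$. So the search succeeds with the probability that a binomial variable with parameters $(\ell,1/N)$ is at least $r$. For $\delta\le(1-x_0)/2$, Chernoff's inequality bounds this by $e^{-2cN}$ with $c=c(x_0)>0$. There are $\binom Nr$ decreasing sequences, and $\binom Nr\le e^{cN}$ if $\delta$ is small.
\end{proof}

We fix such a $\delta$, and call a diagram {\it short} if it has at most $(1-\delta)N$ rows. Much finer information on typical diagrams in this regime is due to Biane \cite{Bia}.

\subsection{A lower bound for polarizations}

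Let $F$ be a polynomial functor, and let $E,V$ be vector spaces. The abelian Lie algebra $\fn:=\Hom(E,V)$ acts on $F(E\oplus V)$. If $S_\lambda(E)\ne0$, let $S_\lambda(E\oplus V)_{[d]}$ be the component of $V$-degree $d$, and put
$$r_d(\lambda):=\frac{\dim S_\lambda(E\oplus V)_{[d]}}{\dim S_\lambda(E)},\qquad
r(\lambda):=\sum_{d\ge0}r_d(\lambda)=\frac{\dim S_\lambda(E\oplus V)}{\dim S_\lambda(E)}.$$
The module $S_\lambda(E\oplus V)$ is irreducible, and $S_\lambda(E)$ is stable under the parabolic subalgebra opposite to $\fn$. By the Poincar\'e--Birkhoff--Witt (PBW) theorem,
\begin{equation}\label{generate}
\fn^dS_\lambda(E)=S_\lambda(E\oplus V)_{[d]}.
\end{equation}
We write $F(E)^{r\ge\tau}$ for the sum of the $\lambda$-parts with $r(\lambda)\ge\tau$, and similarly for $r_d$.

\begin{lem}\label{trace}
For every subspace $W\subset F(E)$ and every $\tau>0$ we have
\begin{align*}
\dim\fn^dW&\ge\tau\dim\bigl(W\cap F(E)^{r_d\ge\tau}\bigr),\\
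\dim U(\fn)W&\ge\int_0^\infty\dim\bigl(W\cap F(E)^{r\ge s}\bigr)\,ds.
\end{align*}
\end{lem}

\begin{proof}
Extend the scalars to $\mathbb C$ and write $F=\bigoplus_\lambda S_\lambda\otimes M_\lambda$. Choose Hermitian products on the $M_\lambda$, and Hermitian products on $S_\lambda(E)$ and $\operatorname{Sym}^d\fn$ which are invariant under the unitary group of $E$. The action map
$$\Phi\colon\operatorname{Sym}^d\fn\otimes F(E)\to F(E\oplus V)$$
has the form $\bigoplus_\lambda\Phi_\lambda\otimes1_{M_\lambda}$. Let $\Pi=\bigoplus_\lambda\Pi_\lambda\otimes1$ be the orthogonal projection onto $(\operatorname{Ker}\Phi)^\perp$, and $\Pi_W$ the orthogonal projection onto $W$. By Schur's lemma the partial trace of $\Pi_\lambda$ over $\operatorname{Sym}^d\fn$ is a scalar, and by (\ref{generate}) this scalar is $r_d(\lambda)$. Regard $r_d$ as a non-negative operator on $F(E)$. The trace of an operator of norm at most one is bounded by its rank, so
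$$\dim\fn^dW=\operatorname{rank}\Pi(1\otimes\Pi_W)\ge\tr\Pi(1\otimes\Pi_W)=\tr(r_d\Pi_W).$$
This implies the first inequality. Summing over $d$ gives $\dim U(\fn)W\ge\tr(r\Pi_W)$. The operator $r$ is the integral over $s>0$ of the orthogonal projections onto $F(E)^{r\ge s}$. The trace of a product of two orthogonal projections is at least the dimension of the intersection of their images, and the second inequality follows.
\end{proof}

\subsection{The case of one new letter}

\begin{prop}\label{oneletter}
Let $\fn=\Hom(H,\Q z)$ and fix $d\ge1$. Suppose $N\to\infty$, $\ell\le x_0N^2+3$ and $\ell/N^2\to x>0$. Then for any subspaces $W\subset\cT_\ell(H)$,
$$\dim\fn^dW\ge\frac{(xN)^d}{d!}\bigl(\dim W-o(\dim\cT_\ell(H))\bigr).$$
\end{prop}

\begin{proof}
Choose $\lambda$ at random, with probability proportional to the dimension of the $\lambda$-part of $\cT_\ell(H)$. By Lemma \ref{trace} it suffices to prove that $d!\,r_d(\lambda)/N^d$ tends to $x^d$ in probability. This variable is bounded, since $r_d\le\dim\operatorname{Sym}^d\fn$ by (\ref{generate}). By Lemma \ref{short} and (\ref{dimtree}), $\lambda$ is short with probability tending to one.

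We first compute the mean. The mean of $r_d$ is $\dim\fn^d\cT_\ell(H)/\dim\cT_\ell(H)$. By (\ref{generate}), $\fn^d\cT_\ell(H)$ consists of all trees of length $\ell$ with $d$ letters $z$, except for the contribution of diagrams with $N+1$ rows. On restriction to $GL(H)$ these give only diagrams with $N$ rows. So their contribution is at most $\binom\ell de^{-cN}N^{\ell-d}$. By (\ref{dimtree}) the mean of $r_d$ is $(1+o(1))\binom\ell dN^{-d}$, and therefore
\begin{equation}\label{mean}
\mathbb E\bigl(d!\,r_d/N^d\bigr)\longrightarrow x^d.
\end{equation}

Now let $\lambda$ be short. In the determinantal formula for the Schur polynomial $s_\lambda(y_1,\dots,y_N,s)$, expand along the variable $s$ and let the $y_i$ tend to $1$. The $d+1$ smallest exponents of $s$ are $0,\dots,d$, and we obtain
$$(1-s)^N\sum_{e\ge0}r_e(\lambda)s^e\equiv
\sum_{j=0}^d(-s)^j\,\frac{\dim S_{\lambda+(1^{N-j})}(H)}{\dim S_\lambda(H)}\pmod{s^{d+1}}.$$
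Put $n_i:=N+1-i$. By Weyl's dimension formula the last quotient is $\binom NjQ_j$, where
$$Q_j:=\prod_{i:\,\lambda_i>0}\frac{1-j/n_i}{1-j/(n_i+\lambda_i)}\in(0,1].$$
There are at most $N$ factors, and $n_i\ge\delta N$ in each. Hence $\log Q_j=j\log Q_1+O(1/N)$. It follows that
$$r_d(\lambda)=\sum_{j=0}^d(-1)^j\binom Nj\binom{N+d-j-1}{d-j}Q_j
=\frac{N^d}{d!}\bigl((1-Q_1)^d+O(1/N)\bigr).$$
By (\ref{mean}) for $d=1$ and $d=2$, the mean of $1-Q_1$ on short diagrams tends to $x$ and its variance tends to zero. The last formula now gives the required convergence for every $d$.
\end{proof}

\section{Application to the density of the Johnson image}
\label{sec:law}

In this section we put $x:=k/N^2=k/4g^2$ and $\beta(x):=x/(e^x-1)$, with $\beta(0)=1$.

\subsection{The limit law}

\begin{thm}\label{main}
For every $x_0<1$, as $g\to\infty$,
$$\Delta_{g,1}(k)=\beta(x)+o(1)\qquad\text{and}\qquad\Delta_g(k)=\beta(x)+o(1),$$
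uniformly for $1\le k\le4x_0g^2$.
\end{thm}

We begin the proof with some reductions. Passing to subsequences, we may suppose that $k$ is constant or tends to infinity. For constant $k$, the cokernel $\fh_{g,1}(k)/\fm_{g,1}(k)$ has dimension $O(g^k)$: stably it is a fixed sum of irreducible $Sp$-modules whose diagrams have at most $k$ boxes (\cite{NW} Theorem 2). The cokernel for the closed surface is a quotient of it. Both targets have dimension of order $g^{k+2}$, so the theorem holds in this case.

If $g,k\to\infty$ with $x\le x_0$, the formulas of \S\ref{app:dim} give
\begin{equation}\label{ratios}
\begin{gathered}
\dim\fh_{g,1}(k)\sim h:=N^{k+2}/k^2,\qquad\dim\cL_k(H)\sim N^k/k=xh,\\
\dim\fh_g(k)\sim e^{-x}h,\qquad\dim\fp_k\sim xe^{-x}h.
\end{gathered}
\end{equation}
Since $\beta(x)-xe^{-x}=e^{-x}\beta(x)$, the assertion for $\Delta_g$ follows from that for $\Delta_{g,1}$ by (\ref{birman}). We treat $\Delta_{g,1}$ in the next two subsections.

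\subsection{The lower bound}

\begin{prop}\label{lower}
If $g,k\to\infty$ with $x\le x_0$, then $\Delta_{g,1}(k)\ge\beta(x)-o(1)$.
\end{prop}

\begin{proof}
Take $H=E\oplus V$ as in \S\ref{subsec:deg} with $\dim V=n:=2\lceil Nk^{-1/10}\rceil$, so that $n=o(N)$. Put $\fn:=\Hom(E,V)$ and
$$W_d:=U(\fn)\cP_{k,d}(E)\subset F_{k,d}(H).$$
The action of $\fn$ commutes with substituting an element of $\cL(V)$ for $z$. By Lemma \ref{deg},
\begin{equation}\label{inside}
W_d|_{z=[v,v']}\subset\fe(k)\qquad\text{for all }v,v'\in V.
\end{equation}

{\it Step 1.} We show that
\begin{equation}\label{large}
\sum_{d\ge1}\dim W_d\ge(1-o(1))N^k/k.
\end{equation}
By the hook content formula,
$$r(\lambda)=\prod_{(i,j)\in\lambda}\frac{N+j-i}{N-n+j-i}.$$
If $\lambda$ is short, each factor is at most $\eta:=\delta N/(\delta N-n)$, and $\eta\to1$. For $s>0$ let $\cL^s\subset\cL_k(E)$ be the sum of the $\lambda$-parts with $\lambda$ short and $r(\lambda)\ge s$. By Proposition \ref{push}, $P_d(\cL^s)$ lies in $F_{k,d}(E)^{r\ge\eta^{-2d}s}$. Filtering $P(\cL^s)$ by the degree in $z$, we get
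$$\dim\cL^s\le\sum_{d\ge1}\dim\bigl(\cP_{k,d}(E)\cap F_{k,d}(E)^{r\ge\eta^{-2d}s}\bigr).$$
Integrate over $s>0$. The left side becomes the total dimension of the $\lambda$-parts of $\cL_k(H)$ with $\lambda$ short. This is $(1-o(1))N^k/k$ by Lemma \ref{short}. By Lemma \ref{trace}, the right side becomes at most $\sum_d\eta^{2d}\dim W_d$.

It remains to remove the factors $\eta^{2d}$. Only $d\le k/2+1$ occurs, and (\ref{dimtree}) gives
$$\dim W_d\le\dim F_{k,d}(H)\le\frac{4\cdot2^d}{d!}\cdot\frac{N^k}{k}+2(N+1)^{k/2+1}.$$
Hence $\sum_d(\eta^{2d}-1)\dim W_d=o(N^k/k)$, and (\ref{large}) follows.

{\it Step 2.} We pass from cyclic words to words by the map $\varrho(\xi):=\sum_YY\partial_Y\xi$, where $Y$ runs over the letters of $E$. It commutes with the substitutions in (\ref{inside}). By (\ref{euler}), its kernel on $\bigoplus_{d\ge1}F_{k,d}(H)$ consists of trees without letters from $E$. This kernel has dimension at most $2^{k+1}n^k=o(N^k/k)$.

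Divide a basis of $V$ into two halves $V_1,V_2$, and order the letters so that those of $V_1$ are larger than those of $V_2$. We call the $m:=n^2/4$ words $vv'$ with $v\in V_1$, $v'\in V_2$ {\it patterns}. They are the leading words of the elements $[v,v']$, and they have no overlaps. For each $d$ choose a basis of $\varrho(W_d)$ with distinct leading words, and let $\mathcal W$ be the set of all these leading words. By Step 1, $\#\mathcal W\ge(1-o(1))N^k/k$.

List the elements $[v,v']$ in any order as $f_1,\dots,f_m$. Let $Z_j$ be the span of the basis vectors whose leading words contain none of the first $j$ patterns. The space $Z_j|_{z=f_j}$ lies in $\varrho(\fe(k))$ by (\ref{inside}), and it lies in the ideal $(f_j)$. By Lemma \ref{subst}, the substitution $z=f_j$ embeds $Z_j$ in $T(H)/(f_1,\dots,f_{j-1})$. So these $m$ spaces are independent, and $\dim\fe(k)\ge\sum_j\dim Z_j$.

Let $\nu(w)$ be the number of distinct patterns occurring in a word $w$. In a random listing, a pattern absent from $w$ precedes all those present with probability $1/(\nu(w)+1)$. Averaging over the listings gives
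\begin{equation}\label{average}
\dim\fm_{g,1}(k)=\dim\fe(k)\ge\sum_{w\in\mathcal W}\frac{m-\nu(w)}{\nu(w)+1}.
\end{equation}

{\it Step 3.} We estimate $\nu(w)$. By (\ref{avoid}), a random word of length at most $k$ in the letters of $H$ avoids a given pattern with probability at least $(\rho_g/N)^k$. Changing one letter changes $\nu$ by at most two. By the bounded differences inequality \cite{Mc}, $\nu$ exceeds
$$\nu_0:=m\bigl(1-(\rho_g/N)^k\bigr)+k^{2/3}$$
with probability at most $\exp(-k^{1/3}/2)$. Deleting the letters $z$ from a word does not decrease $\nu$. So the number of $w\in\mathcal W$ with $\nu(w)>\nu_0$ is at most
$$e^{-k^{1/3}/2}\sum_{d\ge1}\frac{(k+1)^d}{d!}N^{k+2-2d}=O\bigl(kN^ke^{-k^{1/3}/2}\bigr)=o(N^k/k).$$
Since $mx\ge k^{4/5}$, we have $\nu_0+1=(1+o(1))m(1-e^{-x})$. Now (\ref{average}) gives
$$\dim\fm_{g,1}(k)\ge(1-o(1))\frac{N^k}{k}\cdot\frac{e^{-x}}{1-e^{-x}},$$
and the proposition follows from (\ref{ratios}).
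\end{proof}

\subsection{The upper bound}

\begin{proof}[End of the proof of Theorem \ref{main}]
We may suppose that $k/N^2$ converges, and we now write $x$ for its limit. If $x=0$, Proposition \ref{lower} and $\Delta_{g,1}\le1$ suffice. Let $x>0$ and $\fn=\Hom(H,\Q z)$.

Fix $d\ge1$ and let $\xi\in\fm_{g,1}(k+1-d)$. By Proposition \ref{push}, $\gamma_{X_1}\cdots\gamma_{X_d}\xi$ lies in $P(\cL_{k+1}(H))$ for all $X_i\in H$. Its degree in $z$ is at most $d$. Its component of degree $d$ is obtained by applying to $\xi$ the $d$ elements $Y\mapsto(X_i\cdot Y)z$ of $\fn$. Therefore
$$\fn^d\,\fm_{g,1}(k+1-d)\subset\cP_{k+1,d}(H).$$
Insert this in (\ref{count}), apply Proposition \ref{oneletter}, and divide by $N^{k+3}/k^2$. For every fixed $D$ we obtain
$$\sum_{d=1}^D\frac{x^d}{d!}\,\Delta_{g,1}(k+1-d)\le x+o(1).$$
Apply Proposition \ref{lower} to the terms with $d\ge2$, and then let $D\to\infty$. This gives
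$$x\limsup\Delta_{g,1}(k)\le x-(e^x-1-x)\beta(x)=x\beta(x),$$
as required.
\end{proof}

\begin{cor}
Let $g\to\infty$, with $k=k(g)$ arbitrary. Then $\Delta_{g,1}(k)\to1$ if and only if $k/g^2\to0$, and $\Delta_{g,1}(k)\to0$ if and only if $k/g^2\to\infty$.
\end{cor}

\begin{proof}
For $x\le1/2$ use Theorem \ref{main}. For $x\ge1/2$, (\ref{birman}) and \S\ref{app:dim} give $xe^{-x}-o(1)\le\Delta_{g,1}(k)\le(1+x)e^{-x}+o(1)$, uniformly in $x$.
\end{proof}

\begin{rem}
The proportion of the cokernel is $1-\beta(x)=x/2-x^2/12+\cdots$. The first term is the relative size of the space of dihedral words, in which the Enomoto--Satoh trace takes its values \cite{Co}. The Bernoulli numbers also enter the stable formula of \cite{NW}, through the Euler characteristics of \cite{CFGP}, and a formal extrapolation of that formula suggests the function $\beta$. We have used the stable formula only for bounded $k$.
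\end{rem}

\section{The Johnson image in a fixed genus}
\label{sec:fixed}

We now let $k\to\infty$ for a closed surface of fixed genus $g\ge3$, and write $\rho:=\rho_g$. By (\ref{dimh}), $\dim\fh_g(k)\sim(\rho^2-1)\rho^k/k^2$. In \S\ref{subsec:gap} we show that $\fm_g$ is exponentially smaller than this. In \S\ref{subsec:growth} we deduce from Theorem \ref{main} that the exponent is nearly optimal. The letters $C,C_0,C_1$ denote absolute constants.

\subsection{An exponential gap}
\label{subsec:gap}

\begin{thm}\label{gap}
There is a constant $C$ such that, for all $g\ge3$ and $k\ge K:=Cg^2\log g$,
$$\dim\fm_g(k)\le\rho^ke^{-k/K}.$$
In particular $\lambda_g\le\rho\,e^{-1/K}$.
\end{thm}

The Hilbert series of an infinite-dimensional finitely generated graded algebra diverges at its radius of convergence (see \cite{An2}), while that of $U(\fh_g)$ converges at $1/\rho$. This already shows $\lambda_g<\rho$. We make the argument quantitative by discarding the low degrees in dyadic steps.

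\begin{proof}
Put $m_k:=\dim\fm_g(k)$. By (\ref{dimh}), $m_k\le A\rho^k/k^2$ for all $k\ge1$, where $A=C_0\rho^2$ and $C_0\ge1$. Let $\fm^j:=\bigoplus_{k\ge j}\fm_g(k)$, and let $G_j(t)$ be the Hilbert series of $H_1(\fm^j)$. Then
\begin{equation}\label{Gj}
G_1(t)=m_1t,\qquad G_j(1/\rho)\le2A/j,
\end{equation}
where the first formula is Hain's theorem.

The minimal free resolution of $\Q$ over $U(\fm^j)$ has $U(\fm^j)\otimes H_1(\fm^j)$ in homological degree one. It is also a free resolution over $U(\fm^{2j})$. Hence $H_1(\fm^{2j})$ is a subquotient of $U(\fm^j/\fm^{2j})\otimes H_1(\fm^j)$, and coefficientwise
\begin{equation}\label{dyadic}
G_{2j}(t)\le G_j(t)\prod_{j\le k<2j}(1-t^k)^{-m_k}.
\end{equation}
Put $t_j:=e^{1/j}/\rho$, which is less than $1/2$. At $t=t_{2j}$ the logarithm of the product in (\ref{dyadic}) is at most $2\sum_{j\le k<2j}m_kt_{2j}^k\le6A/j$. Since $t_{2j}^2=t_j/\rho$, the Cauchy--Schwarz inequality gives $G_j(t_{2j})^2\le G_j(t_j)G_j(1/\rho)$. Thus the numbers $b_j:=j\log G_j(t_j)$ satisfy
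$$b_{2j}\le b_j+j\log(2A/j)+12A.$$
We have $b_1\le1+\log A\le A$ by (\ref{Gj}), and $j\log(2A/j)\le A$ for all $j$. So when $j$ is a power of two, induction gives $b_j\le A+13A\log_2j$, and then
$$b_{2j}\le13A(1+\log_2j)+j\log(2A/j).$$
Let $j$ be the least power of two exceeding $C_1A\log A$. For $C_1$ large the right side is at most $-2j$, so $G_{2j}(t_{2j})\le1/e$. The Hilbert series of $U(\fm^{2j})$ is bounded by $1/(1-G_{2j})$, and so its value at $t_{2j}$ is less than $2$. Therefore $m_kt_{2j}^k\le1$ for $k\ge2j$. Since $2j=O(g^2\log g)$, the theorem follows.
\end{proof}

By (\ref{birman}) and (\ref{dimp}) we obtain the following.

\begin{cor}
For each $g\ge3$ there is $\theta<1$ such that, as $k\to\infty$,
$$\Delta_g(k)=O(\theta^k)\qquad\text{and}\qquad\dim\fm_{g,1}(k)=\frac{\rho^k}{k}\bigl(1+O(\theta^k)\bigr).$$
\end{cor}

\subsection{A lower bound for the growth rate}
\label{subsec:growth}

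\begin{thm}\label{growth}
There is a constant $C$ such that $\lambda_g\ge2g-C(\log g)/g$ for all $g\ge3$.
\end{thm}

By enlarging $C$ we may suppose that $g$ is large. We apply \S\ref{subsec:deg} with $E$ spanned by $a:=A_1$ and $b:=B_1$. Put
$$\omega_V:=\omega-[a,b],\qquad\overline T:=T(H)/(\omega_V),\qquad\overline\cL:=\cL(H)/(\omega_V)\subset\overline T.$$
Order the letters so that $p:=A_g$ is the largest, and put $q:=B_g$. The leading word of $\omega_V$ is $pq$, so the words without $pq$ form a basis of $\overline T$. We call them normal words.

Let $\widetilde M\subset\cL(H)$ be the smallest subspace which contains $E$ and is stable under $D^0_\xi$ for all $\xi\in\fe$. It is graded by length and by $V$-degree. Let $M_\ell\subset\overline\cL_\ell$ be the image of its part of length $\ell$ with at least two letters from $E$. The group $SL(E)\times Sp(V)$ preserves $M_\ell$. We need three lemmas about these spaces.

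\begin{lem}\label{Mgrowth}
$\limsup_\ell(\dim M_\ell)^{1/\ell}\le\max(\lambda_g,1)$.
\end{lem}

\begin{proof}
Give $\fp$ the increasing filtration by $V$-degree. The surjection $\overline\cL\to\operatorname{gr}\fp$ is bijective, since by (\ref{avoid}) both enveloping algebras have the same Hilbert series. Filter $\fm_{g,*}$ by the amount by which a derivation raises the filtration. Then $\operatorname{gr}\fm_{g,*}\subset\operatorname{Der}(\overline\cL)$ contains the inner derivations. It also contains the Lie algebra $\overline\fe$ of derivations induced by the $D^0_\xi$, $\xi\in\fe$, all of which kill $V$.

No non-zero element of $\overline\cL$ commutes with all of $V$. Indeed, its leading normal word would be a power of every letter of $V$ other than $p,q$. So $\overline\fe$ meets the inner derivations trivially, and
$$\dim\overline\fe(k)\le\dim\fm_{g,*}(k)-\dim\fp_k=\dim\fm_g(k).$$
By the PBW theorem the Hilbert series of $U(\overline\fe)$ converges for $|t|<1/\max(\lambda_g,1)$. The lemma follows because $M_\ell\subset U(\overline\fe)E$.
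\end{proof}

\begin{lem}\label{base}
For large $g$ and $k=g^2$ we have $\dim M_{k+1}\ge N^{k-2}$.
\end{lem}

\begin{proof}
Here $x=1/4$ and $h=16N^{k-2}$ in (\ref{ratios}). The trees with at most two letters from $E$ span a space of dimension $O(k^2(N-2)^{k+2})=o(h)$. On the part of $\fe(k)$ with at least three such letters, consider the map
$$\xi\longmapsto(\partial_a\xi,\partial_b\xi)\in M_{k+1}\oplus M_{k+1}.$$
By (\ref{euler}) and the identity $|u[v,w]|=|[u,v]w|$, its kernel lies in $|\omega_V\cL_k(H)|$. By Theorem \ref{main} and (\ref{ratios}), its rank is at least $(\beta(1/4)-1/4-o(1))h$. This exceeds $h/2$ for large $g$.
\end{proof}

\begin{lem}\label{double}
If $\ell\ge2$ and $(N-5)^m\ge4\ell$, then $\dim M_{2\ell+m-1}\ge\frac1{16}(\dim M_\ell)^2$.
\end{lem}

\begin{proof}
For $u',u\in\widetilde M$ put $\Theta(u',u):=D^0_{|zu'|}(u)\in\cL(H\oplus\Q z)$, where $z$ lies in the radical of the form. We claim that
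\begin{equation}\label{closed}
\Theta(u',u)|_{z=f}\in\widetilde M\qquad\text{for }f\in\cL_{\ge2}(V).
\end{equation}
For $Y\in E$ and $v\in V$ we have $\{|[a,b]v|,|fY|\}^0=-|[f,v]Y|$. By Lemma \ref{deg} and induction on the length of $f$, it follows that $|fY|\in\fe$. Since $\{\xi,|fu'|\}^0=|fD^0_\xi u'|$, we get $|fu'|\in\fe$ for all $u'\in\widetilde M$, and this gives (\ref{closed}). If $u$ and $u'$ each have at least two letters from $E$, so does $\Theta(u',u)$.

Let $\mathcal B$ be the span, modulo $\omega_V$, of the $\Theta(u',u)$ with $u',u\in M_\ell$. We show that $\dim\mathcal B\ge\frac18(\dim M_\ell)^2$. Write $u=\sum_YYL_Y(u)=\sum_YR_Y(u)Y$. For $Y\in\{a,b\}$ the maps $L_Y,R_Y$ descend to $\overline T$. The words of $\Theta(u',u)$ beginning with $z$ add up to $z$ times the image under multiplication of
$$\Psi(u'\otimes u):=\sum_{Y',Y\in\{a,b\}}(Y'\cdot Y)\,R_{Y'}(u')\otimes L_Y(u)\in\overline T_{\ell-1}\otimes\overline T_{\ell-1}.$$

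The map $(L_a,L_b)$ is injective on $M_\ell$. To see this, apply to $u\in\overline\cL$ the derivation which sends $Y\in\{a,b\}$ to $z$ and kills the other letters. The result is $\operatorname{ad}(w)z$ for some $w\in\overline T$, and the words beginning with $z$ show that $w$ is the antipode of $L_Y(u)$. So if $L_Y(u)=0$, then putting $z=Y$ shows that $u$ does not involve $Y$. Likewise $(R_a,R_b)$ is injective on $M_\ell$.

For $s\in SL(E)$, the kernel of $\Psi\circ(1\otimes s)$ is that of the map obtained from $\Psi$ by replacing $(Y'\cdot Y)$ with $(Y'\cdot sY)$. Four such forms span all bilinear forms on $E$, so the four corresponding kernels have zero intersection. Therefore $\dim\operatorname{Im}\Psi\ge\frac14(\dim M_\ell)^2$.

Let $J$ be the kernel of the multiplication $\overline T_{\ell-1}\otimes\overline T_{\ell-1}\to\overline T_{2\ell-2}$. For $s\in Sp(V)$, the space $(1\otimes s)J$ is spanned by the elements
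$$\sum_{i\ge2}\bigl(wA_i\otimes s(B_i)w'-wB_i\otimes s(A_i)w'\bigr),$$
where $w,w'$ are normal words. If $s$ permutes the handles, the leading words $wp\otimes s(q)w'$ of these elements are distinct. Taking such an $s$ with $s(q)\ne q$, we get $J\cap(1\otimes s)J=0$. As $\operatorname{Im}\Psi$ is stable under $1\otimes s$, its intersection with $J$ has at most half its dimension. This proves the bound on $\dim\mathcal B$.

Finally, let $v_0$ be the largest letter of $V$ other than $p,q$. Choose $v_1,\dots,v_m$ freely among the remaining $N-5$ letters of $V$, and put $f:=[\cdots[[v_0,v_1],v_2],\dots,v_m]$. Its leading word is $v_0v_1\cdots v_m$, and the family $\{\omega_V,f\}$ has no overlaps. Represent $\mathcal B$ by combinations of words without $pq$. These words have length $2\ell-1$, and there are at least $4\ell$ choices of $f$. So for some $f$, at least half of the leading words of $\mathcal B$ do not contain $v_0\cdots v_m$. By Lemma \ref{subst}, the substitution $z=f$ has rank at least $\frac12\dim\mathcal B$ as a map from $\mathcal B$ to $\overline T$. By (\ref{closed}) its image lies in $M_{2\ell+m-1}$.
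\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Put $\ell_0:=g^2+1$ and $\ell_{j+1}:=2\ell_j+m_j-1$, where $m_j$ is least with $(N-5)^{m_j}\ge4\ell_j$. Let
$$e_j:=\ell_j\log N-\log\dim M_{\ell_j}\ge0.$$
Lemma \ref{base} gives $e_0\le3\log N$, and Lemma \ref{double} gives $e_{j+1}\le2e_j+C_0\log\ell_j$. Hence
$$\frac{e_{j+1}}{\ell_{j+1}}\le\frac{e_j}{\ell_j}+C_0\frac{\log\ell_j}{\ell_j}.$$
Since $\ell_j\ge2^j\ell_0$, we get $e_j/\ell_j\le C_1(\log N)/N^2$ for all $j$. By Lemma \ref{Mgrowth}, $\lambda_g\ge N\exp(-C_1(\log N)/N^2)\ge N-C_1(\log N)/N$.
\end{proof}

The expansion $\beta(x)=\sum_{j\ge1}xe^{-jx}$ appeared in Step 2 of Proposition \ref{lower}, with one term for each pattern. By (\ref{ratios}), the first term is the size of $\fp_k$, and the others make up $\fm_g(k)$. If the term $j=2$ still dominates $\fm_g(k)$ for large $x$, we are led to the following.

\begin{conj}\label{conj}
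Theorem \ref{main} holds for every $x_0>0$, and $\lambda_g=2g-1/g+o(1/g)$ as $g\to\infty$.
\end{conj}

\appendix

\section{Leading words and dimensions}

This appendix records the standard facts on words and on dimensions that were used above.

\subsection{Families without overlaps}

Order the letters, and order the words of a given length lexicographically. The {\it leading word} of a non-zero homogeneous element is the largest word occurring in it. Let $f_1,\dots,f_m\in T(H)$ be homogeneous, with distinct leading words $w_1,\dots,w_m$. We say that the family {\it has no overlaps} if, in every word, any two occurrences of the $w_i$ are equal or disjoint. Such families were studied by Anick \cite{An1}. A word is {\it normal} if it contains no $w_i$.

For such a family, every word is uniquely of the form $u_0w_{i_1}u_1\cdots w_{i_r}u_r$ with normal $u_j$. By triangularity the products
\begin{equation}\label{basis}
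u_0f_{i_1}u_1\cdots f_{i_r}u_r
\end{equation}
form a basis of $T(H)$. If $y,y'$ belong to this basis, so does $yf_iy'$. Hence the ideal generated by some of the $f_i$ is spanned by the products (\ref{basis}) which involve one of them. In particular the normal words form a basis of $T(H)/(f_1,\dots,f_m)$. Each word is congruent to a combination of normal words that are not larger than it.

\begin{lem}\label{subst}
Let $f_1,\dots,f_m$ have no overlaps. Let $y=\sum_{e\ge d}y_e\in T(H\oplus\Q z)$, where $y_e$ has degree $e$ in $z$. Suppose $y_d$ is non-zero and homogeneous, with a normal leading word. Then $y|_{z=f_m}\notin(f_1,\dots,f_{m-1})$.
\end{lem}

\begin{proof}
Let $u_0zu_1\cdots zu_d$ be the leading word of $y_d$. Expand $y|_{z=f_m}$ in the basis (\ref{basis}) by expanding each subword between the letters $z$. The terms with $r=d$ come only from $y_d$, by replacing each such subword with its normal form. This replacement does not increase words and fixes the leading one. So $u_0f_mu_1\cdots f_mu_d$ has a non-zero coefficient.
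\end{proof}

\subsection{Dimension formulas}
\label{app:dim}

The character of $\cL_\ell$ is $\frac1\ell\sum_{e\mid\ell}\mu(e)p_e^{\ell/e}$, where $\mu$ is the M\"obius function and $p_e$ is a power sum \cite{Re}. Since $\cT_\ell(E)$ is the kernel of the surjection $E\otimes\cL_{\ell-1}(E)\to\cL_\ell(E)$, the space of trees of length $\ell$ in $H\oplus\Q z$ with $d\ge0$ letters $z$ has dimension
\begin{equation}\label{dimtree}
\binom\ell d\frac{N^{\ell-d}}{\ell(\ell-1)}+\epsilon,\qquad|\epsilon|\le2(N+1)^{(\ell+1)/2}.
\end{equation}

The number $\rho=\rho_g$ satisfies $\rho+\rho^{-1}=N$, so $\rho/N=1-N^{-2}+O(N^{-4})$. The words avoiding a fixed word made of two distinct letters have the generating function
\begin{equation}\label{avoid}
\frac1{1-Nt+t^2}=\frac1{(1-\rho t)(1-\rho^{-1}t)}.
\end{equation}
In particular there are at least $\rho^k$ of length $k$. The series (\ref{avoid}) is the Hilbert series of $U(\fp)$, and the PBW theorem gives Labute's formula \cite{La}
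\begin{equation}\label{dimp}
\dim\fp_k=\frac1k\sum_{e\mid k}\mu(e)\bigl(\rho^{k/e}+\rho^{-k/e}\bigr)=\frac{\rho^k}{k}+O(\rho^{k/2}).
\end{equation}
The space $\operatorname{Der}_k(\fp)$ is the kernel of the surjective bracket $H\otimes\fp_{k+1}\to\fp_{k+2}$. Therefore
\begin{equation}\label{dimh}
\begin{aligned}
\dim\fh_g(k)&=N\dim\fp_{k+1}-\dim\fp_{k+2}-\dim\fp_k\\
&=\frac{\rho^{k+2}}{(k+1)(k+2)}-\frac{\rho^k}{k(k+1)}+O(\rho^{(k+3)/2}).
\end{aligned}
\end{equation}
The implied constants in (\ref{dimp}) and (\ref{dimh}) are absolute.

\end{document}
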